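\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\title{Rough Kraichnan noise prevents shocks in the generalized Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Kraichnan transport noise with spatial H\"older exponent below $1/2$ prevents shocks. For the generalized Burgers equation, and for systems of conservation laws with Lipschitz flux in any dimension, we prove a space-time H\"older estimate which is uniform in the viscosity. Every vanishing viscosity limit is therefore almost surely continuous at all positive times, for all bounded data and any positive noise intensity. For the classical Burgers equation the threshold $1/2$ is sharp.
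\end{abstract}

\section{Introduction}

The Burgers equation
\[
\partial_tu=\nu\partial_x^2u-u\partial_xu
\]
is the simplest fluid model that produces singularities: as $\nu\to0$, a decreasing profile steepens into a jump in finite time. A basic question of stochastic fluid dynamics is whether advection by unresolved turbulent scales can stop this. One models such advection by adding a field that is white in time to the particle velocity. For a general flux on $\R^d$ this leads to
\begin{equation}\label{main}
\partial_tu=\nu\Delta u+\dv F(u)+\beta_j\cdot\nabla u\,\dot Z^j ,
\end{equation}
where repeated indices are summed.

Hocquet, Nilssen and Stannat \cite{HNS} studied \eqref{main} with $\nu=1$, a geometric rough path $Z$, and finitely many smooth fields $\beta_j$ which need not be divergence free. They obtained energy estimates by means of a weight adapted to the noise. In their work all smoothing comes from the Laplacian. Here we ask the noise to provide it, and look for a bound
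\begin{equation}\label{aim}
\sup_{0<\nu\le1}\E\|u^\nu\|_{C^\gamma([t_0,T]\times B_1)}<\infty,\qquad 0<t_0<T .
\end{equation}
Such a bound says that no shock forms in the inviscid limit, and that shocks in the initial datum disappear at once.

The available evidence is negative. If the $\beta_j$ are constant, the noise only translates the deterministic solution. This is the standard example of the failure of regularization by noise for nonlinear equations \cite{Fla}. Shock formation for other smooth fields is studied in \cite{ABT}. Transport noise can restore uniqueness for conservation laws with irregular flux \cite{GM}, but the solutions may still have jumps. A noise multiplying the flux improves Sobolev regularity \cite{GS} and can remove shocks at typical times \cite{GG}, though not at all times. For the Navier--Stokes equations, transport noise can prevent blow-up \cite{FL,Agr}. Those results need positive viscosity and a noise chosen according to the size of the data, and they hold with probability close to one.

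We take the $Z^j$ to be independent Brownian motions and $\beta_jZ^j$ to be a Kraichnan field \cite{Kra,LJR} of spatial regularity $\alpha$. Its intensity and compressibility are arbitrary. At scale $r$ this field separates particles in a time of order $r^{2-2\alpha}$, while the flux steepens a front in a time of order $r$. This suggests a threshold at $\alpha=1/2$, and we prove the following.
\begin{itemize}
\item[--] If $\alpha<1/2$, then \eqref{aim} holds for all bounded data and every system with Lipschitz flux. It also holds for every scalar law with locally Lipschitz flux, for the isentropic Euler equations in one dimension, and for the ultra-relativistic Euler equations in three dimensions.
\item[--] If $\alpha\ge1/2$, the classical Burgers equation forms shocks from smooth data.
\end{itemize}

The closest earlier work concerns \emph{anomalous regularization}. A passive scalar in a Kraichnan field gains about $1-\alpha$ derivatives in $L^2(\Omega\times[0,T]\times\R^d)$, uniformly in $\nu$ \cite{GGM,DGP,Row}. The same mechanism has been used for the two-dimensional Euler and related active scalar equations \cite{CM,BGM,GLP,LT}. Estimates of this kind do not give continuity when $d\ge2$, and for $d=1$ they leave room for jumps at exceptional times. Continuity is delicate even at fixed viscosity. The De Giorgi--Nash--Moser theorem of \cite{ASV} needs noise coefficients of class $C^{3+}$, and for bounded coefficients \cite{DG} gives almost sure continuity at each fixed point. For a linear equation with a time-independent random drift, H\"older bounds uniform in the diffusivity are obtained by renormalization in \cite{ABK}.

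The main contribution of this paper is a De Giorgi type theory in which the noise replaces the Laplacian. Several ingredients are borrowed. Reading off Besov regularity from the equation for the two-point function goes back to Kraichnan, and is carried out in sharp form in \cite{DGP}. The principle that a function of finite energy cannot jump, and the use of a logarithm of the solution, come from De Giorgi \cite{DeG} and Moser \cite{Mos}. As in \cite{HNS}, our weight depends on the noise. It moves along a coarse-grained trajectory, like the cylinders of Caffarelli and Vasseur \cite{CV}. We add a two-point estimate for nonlinear functions of the solution, which absorbs the flux without using entropies. We also add an iteration over scales for a fractional moment of an $L^p$ oscillation, with $p$ very large.

Some questions are left open. We do not address uniqueness of the inviscid limit, and our exponent $\gamma$ is very small. The threshold is shown to be sharp only for $d=1$. The classical compressible Euler equations in $d\ge2$ are covered only after truncation of the flux.

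\section{Notation and definitions}

\subsection{Weights and Sobolev spaces}

We write $\jb x=(1+|x|^2)^{1/2}$, $(f,g)=\int fg\,dx$ and $\hat f(k)=\int e^{-ik\cdot x}f\,dx$. The ball of radius $R$ about the origin is $B_R$. Fix an even probability density $\varphi\in C_c^\infty(B_1)$ and put $\varphi_r=r^{-d}\varphi(\cdot/r)$. Our weight is $\rho(x)=\exp(-\jb x^{1/2})$. It is radially decreasing and satisfies
\begin{equation}\label{rho}
|\nabla\rho|\le\rho,\qquad |D^2\rho|\le\frac{C\rho}{\jb x},\qquad \rho(x+z)\le e^{|z|}\rho(x),\qquad \lim_{|x|\to\infty}\frac{\rho(2x)}{\rho(x)}=0 .
\end{equation}
The spaces $L^q(\rho)$ and $H^1(\rho)$ are taken with respect to $\rho\,dx$. Set $|f|_*=\|\rho^{1/2}f\|_{H^{1/2}(\R^d)}$. By \eqref{rho},
\begin{equation}\label{norm}
|f|_*^2\simeq\int|f|^2\rho\,dx+\int_0^1\fint_{|z|=r}\int|f(x+z)-f(x)|^2\rho(x)\,dx\,dz\,\frac{dr}{r^2}.
\end{equation}
Hence this norm is stable under Lipschitz maps and under translations of bounded length. Since $\partial_i$ maps $H^{1/2}$ into $H^{-1/2}$, we have
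\begin{equation}\label{dual}
\Big|\int\rho(x+z)\,f\,\partial_ig\,dx\Big|\le C|f|_*|g|_*,\qquad |z|\le1,\quad g\in H^1(\rho).
\end{equation}
The inequalities of Sobolev and H\"older give
\begin{equation}\label{sob}
\int_G|f|^2dx\le C_R|G|^{1/(2d)}|f|_*^2,\qquad G\subset B_R .
\end{equation}

\subsection{Kraichnan noise, formulation of the equation, and main results}

Fix $\alpha\in(0,1)$ and $a_\parallel,a_\perp\ge0$ with $a_\parallel+(d-1)a_\perp>0$. The Kraichnan covariance is
\[
\Gamma(z)=\int\cos(k\cdot z)\,\mathcal E(k)\,dk,\qquad \mathcal E(k)=\frac{\Pi(k)}{\jb k^{d+2\alpha}},
\]
where
\[
\Pi(k)=a_\parallel\frac{k\otimes k}{|k|^2}+a_\perp\Big(I-\frac{k\otimes k}{|k|^2}\Big).
\]
The noise is divergence free if $a_\parallel=0$. By isotropy $\Gamma(0)=2\kappa I$ for some $\kappa>0$. Choose fields $\beta_j\in C_b^\infty(\R^d;\R^d)$, $j\ge1$, with
\[
\beta_j(x)\otimes\beta_j(y)=\Gamma(x-y).
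\]
For instance, apply the Fourier multiplier $((2\pi)^d\mathcal E)^{1/2}$ to an orthonormal basis of $L^2(\R^d;\R^d)$ whose elements have compactly supported Fourier transforms. Let $Z^j$ be independent Brownian motions for a filtration $(\mathcal F_t)$.

The unknown $u$ takes values in $\R^n$. The flux is $F=(F_1,\dots,F_d)$ with $F_i:\R^n\to\R^n$, and $\dv F(u)=\partial_iF_i(u)$. As is customary for this noise, the Stratonovich equation \eqref{main} is defined by its It\^o form, in which the correction term is $\kappa\Delta u$.

\begin{definition}
Let $\nu>0$. A solution of \eqref{main} is an adapted process with paths in $C([0,T];L^2(\rho))\cap L^2(0,T;H^1(\rho))$ for every $T$, such that for all $\psi\in C_c^\infty(\R^d)$
\begin{equation}\label{weak}
\begin{split}
(u_t,\psi)=(u_0,\psi)&+\int_0^t\big[(\nu+\kappa)(u_s,\Delta\psi)-(F_i(u_s),\partial_i\psi)\big]ds\\
&-\int_0^t(u_s,\dv(\psi\beta_j))\,dZ^j_s .
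\end{split}
\end{equation}
\end{definition}

Since $\sum_j|\beta_j\cdot\nabla u|^2=2\kappa|\nabla u|^2$, the equation is coercive and weakly monotone in $L^2(\rho)$ when $F$ is Lipschitz. It therefore has a unique solution $u^\nu$ for each $u_0\in L^2(\rho)$, and this solution is a Markov process \cite[Chapter 4]{LR}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d,n\ge1$ and $\alpha\in(0,1/2)$. There is $\gamma>0$, depending only on $d,n,\alpha,a_\parallel,a_\perp$, such that for every Lipschitz $F$, every $u_0\in L^\infty(\R^d;\R^n)$ and all $0<t_0<T$,
\begin{equation}\label{holder}
\sup_{0<\nu\le1}\ \sup_{x_0\in\R^d}\E\|u^\nu\|_{C^\gamma([t_0,T]\times(x_0+B_1))}\le C .
\end{equation}
The constant depends on $F$ and $u_0$ only through $\Lip F$ and $\|u_0\|_\infty$.

The laws of $(u^\nu,Z)$ are tight in $C((0,\infty)\times\R^d)\times C([0,\infty))^{\mathbb N}$. Every limit point $(u,Z)$ as $\nu\to0$ satisfies \eqref{weak} with $\nu=0$, and $u$ is almost surely locally $\gamma$-H\"older continuous on $(0,\infty)\times\R^d$.
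\end{theorem}

It is enough that the flux be Lipschitz on an invariant set.

\begin{corollary}\label{cor:examples}
Let $\alpha<1/2$. In each case below, let $u_0$ be bounded with values in $\Sigma$. Then \eqref{main} has a unique solution with values in $\Sigma$ for each $\nu>0$, and all conclusions of Theorem \ref{thm:main} hold.
\begin{enumerate}[label=(\roman*)]
\item The generalized Burgers equation: $n=1$, $d\ge1$, $F$ is locally Lipschitz, and $\Sigma=[-K,K]$ with any $K>0$.
\item The isentropic Euler equations: $d=1$, $u=(\mathsf r,\mathsf m)$, and for any $\vartheta,K>0$
\[
F(u)=-\Big(\mathsf m,\ \frac{\mathsf m^2}{\mathsf r}+\frac{\mathsf r^{2\vartheta+1}}{2\vartheta+1}\Big),\qquad
\Sigma=\Big\{\mathsf r\ge0,\ |\mathsf m|\le K\mathsf r-\frac{\mathsf r^{1+\vartheta}}{\vartheta}\Big\}.
\]
This covers all data with bounded density and velocity, vacuum included.
\item The ultra-relativistic Euler equations: $d=3$, $u=(\mathsf e,\mathsf m)\in\R\times\R^3$, $\Sigma=\{|\mathsf m|\le\mathsf e\}$, and
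\[
F(u)=-\Big(\mathsf m,\ \frac{\mathsf m\otimes\mathsf m}{\mathsf e+\mathsf p}+\mathsf pI\Big),\qquad
\mathsf p=\tfrac13\big(\sqrt{4\mathsf e^2-3|\mathsf m|^2}-\mathsf e\big).
\]
\end{enumerate}
In (ii) and (iii) we set $F(0)=0$.
\end{corollary}

For smoother noise, jumps of order one occur across layers of width $\nu$, as they do without noise.

\begin{theorem}\label{thm:sharp}
Let $d=n=1$, $F(u)=-\frac12u^2$ and $\alpha\in[1/2,1)$. Let $u_0$ be smooth and non-increasing, equal to $1$ on $(-\infty,-1]$ and to $-1$ on $[1,\infty)$. There are $t_0,R,c>0$ such that for all small $\nu$
\[
\E\int_{t_0}^2\sup_{|x|\le R}|u^\nu_t(x+\nu)-u^\nu_t(x)|\,dt\ge c .
\]
In particular, no sequence $u^{\nu_k}$ with $\nu_k\to0$ is tight in $C((0,\infty)\times\R)$.
\end{theorem}

\begin{remark}
For these data, and for every $\alpha$, we show in \eqref{diss} that the mean dissipation up to time $T$ is at least $\frac43T-2$. The rate $\frac43$ is that of the deterministic shock. Thus for $\alpha<1/2$ the noise removes the shock, but the anomalous dissipation persists.
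\end{remark}

\paragraph{Outline of the proof.}
In Section \ref{sec:frame} we rescale the equation and pass to a frame that follows the large eddies. In Section \ref{sec:energy} we derive from the tensored equation an estimate on increments, which gives energy estimates with a gain of half a derivative. In Section \ref{sec:osc} we show that the $L^p$ oscillation drops by an arbitrarily large factor when the scale is halved, provided that $p$ is large and the flux is small. The flux is small at small scales because $\alpha<1/2$. Section \ref{sec:proof} iterates this estimate, and Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}.

\subsection{Scaling and the moving frame}\label{sec:frame}

Until Section \ref{sec:sharp} we assume $\alpha<1/2$. Constants may always depend on $d,n,\alpha,a_\parallel,a_\perp$. Subtracting a constant from $F$, we assume $F(0)=0$.

For $r\in(0,1]$ put
\[
\tau_r=\frac{r^2}{\nu+r^{2\alpha}}\le r^{2-2\alpha}.
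\]
The function $(s,y)\mapsto u_{t+\tau_rs}(x+ry)$ solves an equation of the same type. Its flux is $(\tau_r/r)F$, whose Lipschitz constant is at most $r^{1-2\alpha}\Lip F$. Its viscosity is $1-\lambda$ and its spectral density is
\begin{equation}\label{family}
\mathcal E(k)=\lambda\,(m^2+|k|^2)^{-d/2-\alpha}\,\Pi(k),
\end{equation}
with $m=r$ and $\lambda=r^{2\alpha}/(\nu+r^{2\alpha})$.

Accordingly, from here to the end of Section \ref{sec:osc}, $u$ solves \eqref{weak} with the density \eqref{family}, where
\[
m,\lambda,\nu\in(0,1],\qquad\lambda+\nu\ge1,
\]
and $u_0\in\bigcap_{q<\infty}L^q(\rho)$ is deterministic. \emph{Constants do not depend on $m,\lambda,\nu$ or $u_0$.} The original equation is the case $m=\lambda=1$. Put $Q(z)=\Gamma(0)-\Gamma(z)$.

\begin{lemma}\label{lem:Q}
For $r\in(0,1]$ and $|e|=1$ we have
\[
Q(re)+2\nu I=\ell(r)\,e\otimes e+\ell_\perp(r)(I-e\otimes e),
\]
where $cr^{2\alpha}\le\ell\le C$, $\ 0\le\ell_\perp\le C\ell$ and $r|\ell'|\le C\ell$.
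\end{lemma}

\begin{proof}
The decomposition follows from isotropy. By a change of variables,
\begin{equation}\label{Qscale}
Q(re)=\lambda r^{2\alpha}\int(1-\cos k\cdot e)\,(m^2r^2+|k|^2)^{-d/2-\alpha}\,\Pi(k)\,dk .
\end{equation}
The integral lies between its values at $mr=1$ and $mr=0$. The first is positive in the direction $e$, and the second is finite. Applying $r\partial_r$ multiplies the integrand by a bounded factor. Since $\lambda+\nu\ge1$, the bounds follow.
\end{proof}

The constant $\kappa$ is of order $\lambda m^{-2\alpha}$ and is not uniformly bounded. This is the sweeping of small scales by large ones, which a change of frame removes. We put $v_t=u_t(\cdot+X_t)$ and allow two choices of $X$. In the \emph{fixed frame}, $m=1$ and $X\equiv0$. In the \emph{moving frame}, $m$ is arbitrary and
\[
dX_t=-(\varphi*\beta_j)(X_t)\,dZ^j_t,\qquad X_0=0 .
\]

\begin{lemma}\label{lem:frame}
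In both frames
\begin{equation}\label{veq}
dv=\big[\dv((\nu I+A)\nabla v)+\dv F(v)\big]dt+\sigma_j\cdot\nabla v\,dZ^j .
\end{equation}
Here $A=A(x)$ is a smooth, deterministic, symmetric matrix field, and
\begin{equation}\label{cov}
\sigma_j(t,x)\otimes\sigma_j(t,y)=A(x)+A(y)-Q(x-y),\qquad |A(0)|+\|\nabla A\|_\infty\le C .
\end{equation}
\end{lemma}

\begin{proof}
In the fixed frame take $A=\kappa I$ and $\sigma_j=\beta_j$. In the moving frame, the It\^o--Wentzell formula for translates of a distribution-valued process \cite{Kry} gives \eqref{veq} with $\sigma_j(t,x)=\beta_j(x+X_t)-(\varphi*\beta_j)(X_t)$ and
\[
A(x)=\tfrac12\Gamma(0)-(\varphi*\Gamma)(x)+\tfrac12(\varphi*\varphi*\Gamma)(0)=\frac12\int|e^{ik\cdot x}-\hat\varphi(k)|^2\mathcal E(k)\,dk .
\]
The three terms come from the equation for $u$, the cross variation, and the quadratic variation of $X$. The identity in \eqref{cov} follows by expanding the product. Finally,
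\[
|A(0)|+\|\nabla A\|_\infty\le C\int\big(|1-\hat\varphi(k)|^2+|k||\hat\varphi(k)|\big)|k|^{-d-2\alpha}dk<\infty .\qedhere
\]
\end{proof}

The fields $\sigma_j$ need not be divergence free, so we need a bound on the stochastic integrands.

\begin{lemma}\label{lem:mart}
For $\psi\in C_c^\infty(B_R)$ and $f\in H^1(B_R)$,
\[
\sum_j|(\psi,\sigma_j\cdot\nabla f)|^2\le C_R\|\psi\|_{C^2}^2\|f\|^2_{H^{1/2-\alpha}(B_R)} .
\]
\end{lemma}

\begin{proof}
We may take $f$ scalar. Put $G=\psi\nabla f=\nabla(\psi f)-f\nabla\psi$ and $N=\|G\|_{H^{-1/2-\alpha}}$. Then $N\le C_R\|\psi\|_{C^2}\|f\|_{H^{1/2-\alpha}(B_R)}$. By \eqref{cov}, the sum equals
\[
2\Big(\int AG\Big)\cdot\Big(\int G\Big)+\int\Big[\overline{\hat G(k)}\cdot\mathcal E(k)\hat G(k)-\hat G(0)\cdot\mathcal E(k)\hat G(0)\Big]dk .
\]
As $G$ is supported in $B_R$, we have $|\int AG|+\sup_{|k|\le1}(|\hat G|+|\nabla\hat G|)\le C_RN$. For $|k|\le1$ the bracket is therefore at most $C_RN^2|k|^{1-d-2\alpha}$, which is integrable. For $|k|\ge1$ it is at most $C|k|^{-1-2\alpha}|\hat G(k)|^2$.
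\end{proof}

We also use a qualitative fact: for fixed $m,\lambda,\nu$ and all $q,T<\infty$,
\begin{equation}\label{qual}
\E\Big[\sup_{t\le T}\int\jb{v_t}^q\rho+\int_0^T\!\!\int\jb{v}^q|\nabla v|^2\rho\Big]<\infty .
\end{equation}
For $u$ this is the usual $L^q$ estimate. Apply It\^o's formula to convex approximations of $\jb\cdot^q$ with quadratic growth, absorb the flux into the viscous term by Young's inequality, and use the inequalities of Gronwall and Burkholder--Davis--Gundy. As $q$ is arbitrary, the same computation bounds the second moment of the bracket. The bound passes to $v$ by \eqref{rho}, because $X$ is a multiple of a Brownian motion.

For functions with bounded derivatives and compactly supported test functions, the It\^o formulas below follow by mollifying \eqref{veq} in space, as in \cite[Appendix A]{DHV}. In each case \eqref{qual} removes these two restrictions by dominated convergence, and shows that the stochastic integrals are martingales.

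\section{Energy estimates}\label{sec:energy}

To see where regularity comes from, take $d=1$ and $F=0$. The time-integrated structure function $S(z)=\E\iint|u(x+z)-u(x)|^2dx\,dt$ satisfies $(Q+2\nu)S''\le C\|u_0\|_{L^2}^2$ and $S(0)=S'(0)=0$. Since $1/Q\simeq|z|^{-2\alpha}$ is integrable near zero, $S(z)\lesssim|z|^{2-2\alpha}$ uniformly in $\nu$. This is more than half a derivative, and by \eqref{dual} half a derivative controls the flux.

Given $p\ge2$, put $W(a)=\jb a^{p/2-1}a$ for $a\in\R^n$.

\begin{theorem}\label{thm:energy}
Let $p\ge2$ and $\Lip F\le L$. In both frames,
\[
\sup_{t\le T}\E\int\jb{v_t}^p\rho+\E\int_0^T|W(v_t)|_*^2\,dt\le C_{p,L,T}\int\jb{v_0}^p\rho .
\]
\end{theorem}

\subsection{Tensored equation}

Let $\eta\in C^2(\R^n)$ be convex and non-negative, with $D^2\eta$ of polynomial growth. For $\psi\in C_c^\infty$ or $\psi=\rho$, It\^o's formula and \eqref{cov} give
\begin{equation}\label{ito}
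\begin{split}
d(\eta(v),\psi)={}&\big(\eta(v),\dv((\nu I+A)\nabla\psi)\big)\,dt-\nu\big(D^2\eta(v)[\partial_iv,\partial_iv],\psi\big)\,dt\\
&+\big(D\eta(v)\cdot\dv F(v),\psi\big)\,dt+\big(\psi,\sigma_j\cdot\nabla\eta(v)\big)\,dZ^j .
\end{split}
\end{equation}

Let $\Psi\in C^2(\R^n\times\R^n)$ be symmetric. We call $(\Psi,\eta)$ \emph{admissible} if
\[
\Psi(a,a)=0,\qquad0\le\Psi(a,b)\le\eta(a)+\eta(b),\qquad\pm D_a^2\Psi(a,b)\le D^2\eta(a),
\]
and if $\jb a^{-q}D_a\Psi$ and $\jb a^{-q}\jb b^{-q}D_aD_b\Psi$ are bounded for some $q$. The last condition serves only to justify It\^o's formula. The flux will enter through
\begin{multline*}
\mathcal R_t=\E\int_0^t\Big|\int\rho\,D\eta(v)\cdot\dv F(v)\,dx\Big|ds\\
+\sup_{|z|\le1}\E\int_0^t\Big|\int\rho(x-\tfrac z2)\,D_a\Psi(v(x),v(x-z))\cdot\dv F(v)(x)\,dx\Big|ds .
\end{multline*}

\begin{lemma}\label{lem:two}
Let $(\Psi,\eta)$ be admissible, $t\le T$, and $K=\int\eta(v_0)\rho+\mathcal R_t$. Then
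\begin{equation}\label{one}
\sup_{s\le t}\E\int\eta(v_s)\rho+\nu\,\E\int_0^t\!\!\int D^2\eta(v)[\partial_iv,\partial_iv]\,\rho\le C_TK,
\end{equation}
and for $0<r\le1$
\begin{equation}\label{two}
\fint_{|z|=r}\E\int_0^t\!\!\int\Psi(v_s(x+z),v_s(x))\,\rho(x)\,dx\,ds\,dz\le C_TK\,r^{2-2\alpha}.
\end{equation}
The constant does not depend on $\Psi$, $\eta$ or $F$.
\end{lemma}

\begin{proof}
By \eqref{rho} and \eqref{cov}, $|\dv((\nu I+A)\nabla\rho)|\le C\rho$. So \eqref{one} follows from \eqref{ito} and Gronwall's lemma.

For $|z|\le1$ write $x=\xi+z/2$, $y=\xi-z/2$ and $h=\Psi(v(x),v(y))$. Apply It\^o's formula to $\int\rho(\xi)h\,d\xi$, regarding $\xi\mapsto(v(x),v(y))$ as the unknown. By \eqref{cov}, all terms containing $A$ and two gradients of $v$ cancel. What remains is
\begin{equation}\label{tensor}
\begin{split}
\frac d{dt}\E\int\rho h\,d\xi={}&-\E\int\rho\,(Q(z)+2\nu I):\nabla_x\nabla_yh\,d\xi\\
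&-\nu\,\E\int\rho\,\big(D_a^2\Psi[\partial_iv(x),\partial_iv(x)]+D_b^2\Psi[\partial_iv(y),\partial_iv(y)]\big)\,d\xi\\
&-\E\int\nabla\rho\cdot\big((\nu I+A(x))\nabla_xh+(\nu I+A(y))\nabla_yh\big)\,d\xi\\
&+\E\int\rho\,\big(D_a\Psi\cdot\dv F(v)(x)+D_b\Psi\cdot\dv F(v)(y)\big)\,d\xi .
\end{split}
\end{equation}
We integrate over $[0,t]$ and put $S(z)=\E\int_0^t\int\rho h\,d\xi\,ds$. Admissibility and \eqref{one} show that $\E\int\rho h\,d\xi\le CK$ at each time, and that the second line contributes $O(K)$. The fourth line contributes at most $2\mathcal R_t$ in absolute value.

For the other two lines we use $\nabla_x=\frac12\nabla_\xi+\nabla_z$ and $\nabla_y=\frac12\nabla_\xi-\nabla_z$. The symmetric part of $-\nabla_x\nabla_y$ is $D_z^2-\frac14D_\xi^2$. By \eqref{qual}, the function $\E\iint\rho\,\nabla_x\nabla_yh$ is continuous in $z$, so $S$ is of class $C^2$. After moving $D^2_\xi$ onto $\rho$, the first line contributes $(Q+2\nu I):D^2S+O(K)$. The integrand of the third line is
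\[
\nabla\rho\cdot\big(\nu I+\tfrac12A(x)+\tfrac12A(y)\big)\nabla_\xi h+\nabla\rho\cdot(A(x)-A(y))\nabla_zh .
\]
We integrate the first term by parts in $\xi$. In the second we take the $z$-derivative outside, at the cost of a term bounded by $C\rho h$. Altogether,
\begin{equation}\label{elliptic}
(Q+2\nu I):D^2S\le CK+\dv H,\qquad H(z)=\E\int_0^t\!\!\int h\,(A(x)-A(y))\nabla\rho\,d\xi\,ds .
\end{equation}
The field $H$ is of class $C^1$, and $|H(z)|\le CK|z|$.

Let $\bar S(r)$ and $\bar H(r)$ be the averages of $S$ and $H\cdot z/|z|$ over $\{|z|=r\}$. Since $S\ge0=S(0)$, we have $\bar S(0)=\bar S'(0)=0$. Averaging \eqref{elliptic} gives
\[
\ell\bar S''+\frac{d-1}r\ell_\perp\bar S'\le CK+\bar H'+\frac{d-1}r\bar H,\qquad|\bar H|\le CKr .
\]
Put $Y=\bar S'-\bar H/\ell$. Then $Y(0+)=0$, and by Lemma \ref{lem:Q}
\[
\ell Y'+\frac{d-1}r\ell_\perp Y\le CK+\frac{\bar H}r\Big(d-1+\frac{r\ell'}\ell-(d-1)\frac{\ell_\perp}\ell\Big)\le CK .
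\]
Hence $Y'\le CKr^{-2\alpha}$ wherever $Y>0$, and so $Y\le CKr^{1-2\alpha}$. The same bound then holds for $\bar S'$. Integrating once more gives \eqref{two}, as $\rho(\xi)\simeq\rho(y)$.
\end{proof}

We shall use the following substitute for $|a-b|^2$:
\[
\Psi_0(a,b)=|a|^2+|b|^2-2\theta\,a\cdot b,\qquad\theta=\frac{2\jb a\jb b}{\jb a^2+\jb b^2}\in(0,1].
\]
It vanishes on the diagonal and equals $\theta|a-b|^2+(1-\theta)(|a|^2+|b|^2)$. This and direct differentiation give
\begin{equation}\label{psi0}
\tfrac12|a-b|^2\le\Psi_0\le2|a|^2+2|b|^2,\qquad|D_a\Psi_0|\le C\jb a,\qquad|D^2\Psi_0|\le C .
\end{equation}
Its advantage is that the bound on $D_a\Psi_0$ does not involve $b$.

\begin{corollary}\label{cor:cacc}
Let $n=1$ and $F=0$. Let $g\in C^2(\R)$ be convex and non-negative, with $g''$ of polynomial growth. With a constant independent of $g$,
\[
\E\int_0^1|g(v_t)|_*^2\,dt\le C\int(1+g(v_0))^2\rho .
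\]
\end{corollary}

\begin{proof}
For $\Psi(a,b)=\Psi_0(g(a),g(b))$ we have $|\partial_a^2\Psi|\le C(g'^2+(1+g)g'')$. So $\Psi$ is admissible with $\eta=C(1+g)^2$. Insert \eqref{one} and \eqref{two} into \eqref{norm}, and use $\int_0^1r^{-2\alpha}dr<\infty$.
\end{proof}

\subsection{The flux term}

\begin{lemma}\label{lem:flux}
Let $q=p/2\ge1$. Let $\omega\in C^1(\R^n\times\R^n;\R^n)$ satisfy
\[
|\omega|\le\jb a^{2q-1},\qquad|D_a\omega|\le\jb a^{2q-2},\qquad|D_b\omega|\le\jb a^{q-1}\jb b^{q-1}.
\]
If $W(f)\in H^1(\rho)$ and $|z|\le1$, then
\[
\Big|\int\rho(x-\tfrac z2)\,\omega(f(x),f(x-z))\cdot\dv F(f)(x)\,dx\Big|\le C_p\Lip F\,\big(1+|W(f)|_*^2\big).
\]
\end{lemma}

\begin{proof}
We may assume $\Lip F=1$, so that $|F(a)|\le|a|$. By the product rule,
\[
\partial_iF_i(f)=\jb f^{1-q}\,\partial_i\big(\jb f^{q-1}F_i(f)\big)-\frac{q-1}q\jb f^{-q}F_i(f)\,\partial_i\jb f^q .
\]
So the integral is a sum of terms of the form \eqref{dual}. Their factors are components of
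\[
\jb a^{1-q}\omega,\qquad\jb a^{q-1}F_i(a),\qquad\jb a^{-q}\,\omega\cdot F_i(a),\qquad\jb a^q,
\]
evaluated at $(a,b)=(f(x),f(x-z))$. Each such function $G$ satisfies $|G(0,0)|\le C_p$, $|D_aG|\le C_p\jb a^{q-1}$ and $|D_bG|\le C_p\jb b^{q-1}$. The map $W$ is a diffeomorphism of $\R^n$ with $DW(a)\ge\jb a^{q-1}I$. Hence $G$ is a $C_p$-Lipschitz function of $(W(a),W(b))$. By \eqref{norm}, each factor has $|\cdot|_*$ norm at most $C_p(1+|W(f)|_*)$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:energy}}

Take $\Psi(a,b)=\Psi_0(W(a),W(b))$ and $\eta(a)=C_p\jb a^p$. By \eqref{psi0}, both $D_a\Psi$ and $D\eta$ satisfy the hypotheses of Lemma \ref{lem:flux} up to a constant factor. Since $D^2\jb a^p\ge\jb a^{p-2}I$, the pair is admissible when $C_p$ is large. Put
\[
K_t=\int\jb{v_0}^p\rho+\E\int_0^t|W(v_s)|_*^2\,ds .
\]
This is finite by \eqref{qual}, and $K_t\ge\int\rho$. In the rest of this proof, constants depend on $p,L,T$. Lemma \ref{lem:flux} gives $\mathcal R_t\le CK_t$, so \eqref{one} gives $\E\int\jb{v_t}^p\rho\le CK_t$.

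Now estimate $|W(v_s)|_*$ by \eqref{norm}. For $r\le r_1$ use \eqref{two}, and for the other terms use the bound just proved. This gives
\[
K_t\le K_0+Cr_1^{1-2\alpha}K_t+\frac C{r_1}\int_0^tK_s\,ds,\qquad0<r_1\le1 .
\]
Choose $r_1$ with $Cr_1^{1-2\alpha}\le\frac12$ and apply Gronwall's lemma.\hfill$\qed$

\section{Decay of oscillation}\label{sec:osc}

For $f:\R^d\to\R^n$ define the oscillation at scale $r$ around $x$ by
\[
\Phi_r(f;x)=\sum_{i=1}^n\min_{c\in\R}\int|f^i(x+ry)-c|^p\rho(y)\,dy,\qquad\Phi_r(f)=\Phi_r(f;0).
\]
We do not take the $p$-th root. Thus a relative gain of $K/p$ in the amplitude of $f$ is worth a factor $e^{-K}$. In this section we work in the moving frame and write $\EE\,Y_t=\E\int_0^1Y_t\,dt$.

\begin{theorem}\label{thm:osc}
For every $\eps>0$ there are $p\ge4$ and $\delta>0$ such that, if $\Lip F\le\delta$, then
\begin{equation}\label{osc}
\EE\,\Phi_{1/2}(v_t)^{2/3}\le\eps\,\Phi_1(v_0)^{2/3}.
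\end{equation}
\end{theorem}

The power $2/3$ provides uniform integrability in time and in probability, as the next lemma shows.

\begin{lemma}\label{lem:ui}
Consider a sequence of random fields $g_t$ and random sets $G_t\subset\R^d$. Suppose that $\EE|g_t|_*^2$ stays bounded, and that $\EE|G_t\cap B_R|\to0$ for every $R$. Then
\[
\EE\Big(\int_{G_t}|g_t(x)|^2\rho(2x)\,dx\Big)^{2/3}\to0 .
\]
\end{lemma}

\begin{proof}
By \eqref{sob} and H\"older's inequality, this quantity is at most
\[
\Big[C_R\big(\EE|G_t\cap B_R|\big)^{1/(3d)}+\sup_{|x|\ge R}\Big(\frac{\rho(2x)}{\rho(x)}\Big)^{2/3}\Big]\big(\EE|g_t|_*^2\big)^{2/3}.
\]
Pass to the limit, and then let $R\to\infty$.
\end{proof}

\subsection{A logarithmic estimate}

In this subsection and the next, $n=1$, $F=0$, and $p=J^2$ for an integer $J\ge3$. We consider data with
\begin{equation}\label{normal}
\int|v_0|^p\rho=1,\qquad\int_{\{v_0>0\}}\varphi\le\frac12 .
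\end{equation}
Constants do not depend on $J$. Limits are taken as $J\to\infty$, and they are uniform in $m,\lambda,\nu$ and $v_0$. Corollary \ref{cor:cacc} gives
\begin{equation}\label{wbound}
\EE|w_t|_*^2\le C,\qquad w=|v|^{p/2}.
\end{equation}

\begin{lemma}\label{lem:log}
For every $R\ge1$, $\ \EE\,|\{v_t>1-1/J\}\cap B_R|\to0$.
\end{lemma}

\begin{proof}
We use the truncated logarithmic series $\phi_J(s)=\sum_{j=3}^Js_+^j/j$, which is convex and of class $C^2$. It satisfies
\begin{gather}
(\phi_J')^2\le\phi_{2J}'',\qquad\phi_J(1-1/J)\ge\log J-3,\label{phi1}\\
\phi_J(s)\le(\log J)\mathbf 1_{s>0}+s_+^q\quad\text{for every }q\ge J.\label{phi2}
\end{gather}
The first inequality follows by comparing coefficients, the second from $(1-1/J)^j\ge1-j/J$, and the third from $s^j\le1+(j/q)s^q$ for $s>0$.

Put $V=\phi_J(v)/\log J$ and $\bar V_t=(V_t,\varphi)$. By \eqref{phi2}, \eqref{normal} and Corollary \ref{cor:cacc},
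\begin{equation}\label{Vbounds}
0\le V\le1+\frac w{\log J},\qquad\bar V_0\le\frac12+\frac C{\log J},\qquad\EE|V_t|_*^2\le C .
\end{equation}

\emph{Step 1: $V$ becomes constant in space.} Take $\Psi(a,b)=\jb{\phi_J(a)-\phi_J(b)}-1$. The first two derivatives of $\jb\cdot$ are bounded by one, so $|\partial_a^2\Psi|\le(\phi_J')^2+\phi_J''\le2\phi_{2J}''$. Thus $\Psi$ is admissible with $\eta=2\phi_{2J}$. By \eqref{phi2}, $\int\eta(v_0)\rho\le C\log J$. Put
\[
\omega(z)=\EE\int|V_t(x+z)-V_t(x)|\,\rho(x)\,dx .
\]
Since $\Psi(a,b)\ge|\phi_J(a)-\phi_J(b)|-1$, Lemma \ref{lem:two} gives
\[
\fint_{|z|=r}\omega(z)\,dz\le Cr^{2-2\alpha}+\frac C{\log J},\qquad r\le1 .
\]
By the triangle inequality and \eqref{rho}, $\omega(z)\le e^{|z|}k\,\omega(z/k)$ for every integer $k\ge1$. Hence, for $k\ge2R$,
\[
\EE\|V_t-\bar V_t\|_{L^1(B_R)}\le C\int_{B_{2R}}\omega(z)\,dz\le C_R\Big(k^{2\alpha-1}+\frac k{\log J}\Big).
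\]
Let $J\to\infty$ and then $k\to\infty$. Since $\alpha<1/2$, we obtain
\begin{equation}\label{const}
\EE\|V_t-\bar V_t\|_{L^1(B_R)}\to0 .
\end{equation}

\emph{Step 2: the constant does not increase.} Put $Y_t=\|V_t-\bar V_t\|_{L^1(B_1)}$. Apply \eqref{ito} with $\eta=\phi_J/\log J$ and $\psi=\varphi$, and drop the viscous term. As $\dv((\nu I+A)\nabla\varphi)$ has integral zero,
\begin{equation}\label{mean}
\bar V_t\le\bar V_0+C\int_0^1Y_s\,ds+M_t,\qquad M_t=\int_0^t\big(\varphi,\sigma_j\cdot\nabla(V_s-\bar V_s)\big)\,dZ^j_s .
\end{equation}
By \eqref{Vbounds}, $Y_t\le C+C|w_t|_*/\log J$, and therefore $Y_t^2\le CY_t+C|w_t|_*^2/(\log J)^2$. So \eqref{wbound} and \eqref{const} imply $\EE\,Y_t^2\to0$.

The embedding $H^{1/2}(B_1)\subset H^{1/2-\alpha}(B_1)$ is compact. By Lemma \ref{lem:mart} and Ehrling's lemma, for every $\eps'>0$,
\[
\sup_{t\le1}\E M_t^2\le C\,\EE\|V_t-\bar V_t\|^2_{H^{1/2-\alpha}(B_1)}\le\eps'\,\EE|V_t|_*^2+C_{\eps'}\,\EE\,Y_t^2 .
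\]
Hence $\sup_{t\le1}\E M_t^2\to0$. Now \eqref{mean} and \eqref{Vbounds} give $\EE(\bar V_t-\frac12)_+\to0$. With \eqref{const}, this yields $\EE\int_{B_R}(V_t-\frac12)_+\to0$. By \eqref{phi1}, $V_t\ge\frac34$ on $\{v_t>1-1/J\}$ when $J$ is large, and the lemma follows.
\end{proof}

\subsection{The linear equation}

\begin{lemma}\label{lem:linear}
Let $n=1$ and $F=0$. For every $\eps>0$, \eqref{osc} holds with $p=J^2$ for all large $J$.
\end{lemma}

\begin{proof}
If $\Phi_1(v_0)=0$, then $v$ is constant. Otherwise we subtract the minimizing constant, divide by $\Phi_1(v_0)^{1/p}$, and change the sign of $v$ if necessary. Then \eqref{normal} holds.

We test the minimum in $\Phi_{1/2}(v_t)$ with $c=-K/p$, where $K\ge1$ is fixed and $p\ge4K$. For real $s$ we have
\[
|s+K/p|^p\le
\begin{cases}
(3/4)^p&\text{if }|s|\le\frac12,\\
e^{2K}|s|^p&\text{if }|s|\ge\frac12,\\
e^{-K/2}|s|^p&\text{if }-2\le s\le-\frac12 .
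\end{cases}
\]
Moreover $s^p\le e^{-J}$ for $0\le s\le1-1/J$. With $G_t=\{v_t<-2\}\cup\{v_t>1-1/J\}$, it follows that
\begin{align*}
\Phi_{1/2}(v_t)&\le2^d\int|v_t(x)+K/p|^p\rho(2x)\,dx\\
&\le C\Big[(3/4)^p+e^{2K-J}+e^{-K/2}|w_t|_*^2+e^{2K}\int_{G_t}w_t(x)^2\rho(2x)\,dx\Big].
\end{align*}
By \eqref{wbound}, $\EE|\{v_t<-2\}\cap B_R|\le C_R2^{-p}$. Together with Lemma \ref{lem:log}, this gives $\EE|G_t\cap B_R|\to0$ for every $R$. So Lemma \ref{lem:ui} applies to the last term, and
\[
\EE\,\Phi_{1/2}(v_t)^{2/3}\le Ce^{-K/3}+o(1)\qquad\text{as }J\to\infty .
\]
Choose first $K$ and then $J$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:osc}}

Fix $p$ so that Lemma \ref{lem:linear} holds with $\eps/(4n)$. For $c\in\R^n$ and $N>0$, the function $(v-c)/N$ solves \eqref{veq} with the flux $a\mapsto(F(c+Na)-F(c))/N$, which has the same Lipschitz constant. So we may assume
\[
\Phi_1(v_0)=\sum_i\int|v_0^i|^p\rho=1 .
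\]
Let $\tilde v$ be the solution with zero flux and the same datum, in the same frame. Its components decouple, so
\[
\EE\,\Phi_{1/2}(\tilde v_t)^{2/3}\le\eps/4 .
\]
Put $e=v-\tilde v$. Since $|s+s'|^p\le2|s|^p+C_p|s'|^p$,
\[
\Phi_{1/2}(v_t)\le2\Phi_{1/2}(\tilde v_t)+C_p\int|e_t(x)|^p\rho(2x)\,dx .
\]
It remains to show that $\EE(\int|e_t|^p\rho(2x)\,dx)^{2/3}\to0$ as $\delta\to0$, uniformly in $m,\lambda,\nu,v_0$ and $F$.

For $\delta\le1$, Theorem \ref{thm:energy} with the exponents $p$ and $2$ gives
\[
\EE\big(|W(v_t)|_*^2+|W(\tilde v_t)|_*^2+|v_t|_*^2+|e_t|_*^2\big)\le C_p .
\]
The difference $e$ solves the linear equation with source $\dv F(v)$ and datum zero. The computation leading to \eqref{one}, followed by \eqref{dual}, gives
\[
\sup_{t\le1}\E\int|e_t|^2\rho\le C\,\EE\Big|\int\rho\,e_t\cdot\dv F(v_t)\Big|\le C\delta\,\EE\big(|e_t|_*|v_t|_*\big)\le C_p\delta .
\]
So the sets $G_t=\{|e_t|>\delta^{1/4}\}$ satisfy $\EE|G_t\cap B_R|\le C_{p,R}\,\delta^{1/2}$. Finally,
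\[
|e_t|^p\le\delta^{p/4}+C_p\big(|W(v_t)|^2+|W(\tilde v_t)|^2\big)\mathbf 1_{G_t},
\]
and Lemma \ref{lem:ui} completes the proof.\hfill$\qed$

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We return to the original equation and write $u=u^\nu$. The noise is homogeneous, so we may take $x_0=0$. For the same reason, Theorem \ref{thm:energy} in the fixed frame gives, for every $q\ge2$,
\begin{equation}\label{apriori}
\sup_{t\le T}\ \sup_{z\in\R^d}\E\int\jb{u_t(x+z)}^q\rho(x)\,dx+\E\int_0^T|u_t|_*^2\,dt\le C .
\end{equation}
Here $C$ depends on $q$, $T$, $\Lip F$ and $\|u_0\|_\infty$, but not on $\nu$.

\subsection{The H\"older estimate}

\emph{Step 1: iteration over scales.} Put
\[
\theta=\frac\alpha4,\qquad\mu=\frac{d+1}\theta,\qquad M=(2d+3)\mu+1,\qquad D_r(t)=\E\int\Phi_r(u_t;x)^{1/2}\rho(x)\,dx .
\]
Let $p$ and $\delta$ be given by Theorem \ref{thm:osc}, for a value of $\eps$ to be fixed shortly. Let $t\ge0$, and let $r\le1$ satisfy $r^{1-2\alpha}\Lip F\le\delta$.

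The equation $d\xi=-(\varphi_r*\beta_j)(\xi)\,dZ^j$ has a smooth covariance with bounded derivatives. It therefore generates a flow of diffeomorphisms of $\R^d$ \cite[Section 4.6]{Kun}. Let $\xi_s$ be the flow map from time $t$ to time $t+s\tau_r$. We have
\[
\sum_j|\varphi_r*\beta_j|^2\le C,\qquad\sum_j|\nabla\varphi_r*\beta_j|^2\le Cr^{2\alpha-2}\le\frac C{\tau_r}.
\]
The first bound controls the displacement, and the second controls the linear equation for $\nabla\xi_s$. Hence
\[
\mathcal J_s(x)=e^{|\xi_s(x)-x|}\,|\det\nabla\xi_s(x)|\quad\text{satisfies}\quad\E[\mathcal J_s(x)^4\mid\mathcal F_t]\le C_0^4,\qquad0\le s\le1,
\]
where $C_0$ depends only on $d,\alpha,a_\parallel,a_\perp$.

Fix $x$ and condition on $\mathcal F_t$. By the Markov property, $(s,y)\mapsto u_{t+s\tau_r}(\xi_s(x)+ry)$ is the rescaled solution in the moving frame of Section \ref{sec:frame}. Its datum lies in every $L^q(\rho)$ almost surely, and its flux is $\delta$-Lipschitz. So Theorem \ref{thm:osc} gives
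\[
\E\Big[\int_0^1\Phi_{r/2}(u_{t+s\tau_r};\xi_s(x))^{2/3}ds\,\Big|\,\mathcal F_t\Big]\le\eps\,\Phi_r(u_t;x)^{2/3}.
\]
Change variables by $\xi_s$, and use \eqref{rho} and the conditional H\"older inequality with exponents $4/3$ and $4$:
\begin{align*}
\int_0^1D_{r/2}(t+s\tau_r)\,ds&\le\int\E\int_0^1\Phi_{r/2}(u_{t+s\tau_r};\xi_s(x))^{1/2}\mathcal J_s(x)\,ds\,\rho(x)\,dx\\
&\le C_0\,\eps^{3/4}D_r(t).
\end{align*}
We now fix $\eps$ by $C_0\eps^{3/4}=2^{-M}$. Then $p$ and $\delta$ depend only on $d,n,\alpha,a_\parallel,a_\perp$. Integration over $t\in[t',T]$ gives
\[
\int_{t'+\tau_r}^TD_{r/2}(t)\,dt\le2^{-M}\int_{t'}^TD_r(t)\,dt .
\]

From now on, constants may depend on $t_0$, $T$, $\Lip F$ and $\|u_0\|_\infty$. Choose $r_0\le\min(1,t_0/2)$ with $r_0^{1-2\alpha}\Lip F\le\delta$, and put $r_k=2^{-k}r_0$. Then $\sum_k\tau_{r_k}\le t_0$. By \eqref{apriori} and the Cauchy--Schwarz inequality, $D_{r_0}\le C$ on $[0,T]$. Iterating, we find
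\[
\int_{t_0}^TD_{r_k}(t)\,dt\le C2^{-Mk}.
\]
Put $f_k=(\varphi_{r_{k+1}}-\varphi_{r_k})*u$ and $\mathcal C=[t_0,T]\times B_1$. The kernel has integral zero, so $|f_k(t,x)|\le C\Phi_{r_k}(u_t;x)^{1/p}$. With $q=p/2$ we conclude that
\begin{equation}\label{small}
\E\|f_k\|_{L^q(\mathcal C)}^q\le C2^{-Mk}.
\end{equation}

\emph{Step 2: regularity in time.} Put $G_t=1+\|u_t\|_{H^{1/2-\alpha}(B_2)}$ and $b=2/(1-\alpha)>2$. Interpolation and Young's inequality give
\[
G_t^b\le C\big(1+\|u_t\|^2_{H^{1/2}(B_2)}+\|u_t\|^4_{L^2(B_2)}\big),
\]
so $\E\int_0^TG_t^b\,dt\le C$ by \eqref{apriori}. Let $\psi\in C_c^\infty(B_2)$. From \eqref{weak}, Lemma \ref{lem:mart} and the Burkholder--Davis--Gundy inequality,
\[
\E|(u_t-u_s,\psi)|^b\le C\|\psi\|_{C^2}^b\,|t-s|^{b/2-1}\,\E\int_s^tG_{t'}^b\,dt',\qquad 0\le s\le t\le T .
\]
Integrate against $|t-s|^{-1-\sigma b}\,ds\,dt$, where $\sigma=\frac12-\frac\alpha4$. Since $\sigma<\frac12$, this bounds $(u,\psi)$ in $L^b(\Omega;W^{\sigma,b}(0,T))$ by $C\|\psi\|_{C^2}$. As $\sigma-1/b=\theta$, we get
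\[
\E\|(u,\psi)\|_{C^\theta([0,T])}\le C\|\psi\|_{C^2}.
\]
Apply this to the derivatives of $\varphi_r(x-\cdot)$ of order at most $d+1$, and use the embedding $W^{d+1,1}(B_1)\subset W^{1,\infty}(B_1)$ in the variable $x$. The result is
\begin{equation}\label{large}
\E\|\varphi_r*u\|_{C^\theta(\mathcal C)}\le Cr^{-(2d+3)},\qquad r\le1 .
\end{equation}

\emph{Step 3: interpolation.} A function $f\in C^\theta(\mathcal C)$ satisfies $|f|\ge\frac12\|f\|_\infty$ on a set of measure at least $c(\|f\|_\infty/\|f\|_{C^\theta})^\mu$. Thus
\[
\|f\|_\infty^{q+\mu}\le C\|f\|_{L^q}^q\|f\|_{C^\theta}^\mu .
\]
By \eqref{small}, \eqref{large}, H\"older's inequality and the choice of $M$,
\[
\E\|f_k\|_{L^\infty(\mathcal C)}\le C2^{-k/(q+\mu)}.
\]
Choose $\chi\in(0,1)$ with $\chi(2d+3)<(1-\chi)/(q+\mu)$, and put $\gamma=\chi\theta$. Since $\|f\|_{C^\gamma}\le C\|f\|_\infty^{1-\chi}\|f\|_{C^\theta}^\chi$, the numbers $\E\|f_k\|_{C^\gamma(\mathcal C)}$ decay geometrically. At each time, $u=\varphi_{r_0}*u+\sum_{k\ge0}f_k$ in $L^2_{\rm loc}$. This proves \eqref{holder}.

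\subsection{The inviscid limit}

Tightness follows from \eqref{holder} and the Arzel\`a--Ascoli theorem. Consider a sequence $\nu\to0$ along which the laws converge. By Skorokhod's theorem we may assume that $(u^\nu,Z^\nu)\to(u,Z)$ almost surely, locally uniformly. The independence of the increments of $Z^\nu$ from the past passes to the limit. Hence the $Z^j$ are independent Brownian motions for the filtration generated by $(u,Z)$. By Fatou's lemma, $u$ satisfies \eqref{holder} and \eqref{apriori}.

The $L^4$ bound in \eqref{apriori} gives convergence in $L^2(\Omega\times(0,T)\times B_R)$. Interpolation with the $H^{1/2}$ bound gives convergence in $L^2(\Omega\times(0,T);H^{1/2-\alpha}(B_R))$. Lemma \ref{lem:mart} extends to this space by density. So the stochastic integrands in \eqref{weak} converge in $L^2(\Omega\times(0,T);\ell^2)$. When the integrands converge in this sense and the Brownian motions converge uniformly, the stochastic integrals converge in probability \cite[Lemma 2.1]{DGT}. Thus $u$ satisfies \eqref{weak} with $\nu=0$.\hfill$\qed$

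\subsection{Invariant regions and the proof of Corollary \ref{cor:examples}}

We use the criterion of Chueh, Conley and Smoller \cite{CCS} in the following form.

\begin{lemma}\label{lem:inv}
Let $\alpha\in(0,1)$. Let $\Sigma\subset\R^n$ be closed and convex, with nearest point projection $\pi$, and let $F$ be Lipschitz on $\Sigma$. Suppose that, outside a finite set, $\partial\Sigma$ is a smooth hypersurface on which $F$ is smooth and each $DF_i(a)$ maps the tangent space at $a$ into itself. If $u_0$ is bounded with values in $\Sigma$, then the solution with flux $F\circ\pi$ takes values in $\Sigma$.
\end{lemma}

\begin{proof}
The function $\eta(a)=\frac12|a-\pi a|^2$ is convex, with Lipschitz gradient $a-\pi a$. We claim that
\[
(u-\pi u)\cdot\partial_iF_i(\pi u)=0\quad\text{almost everywhere}.
\]
This is clear where $u\in\Sigma$. Where $\pi u$ lies in the finite exceptional set, the derivatives of $F(\pi u)$ vanish almost everywhere. At almost every other point, $\partial_i(\pi u)$ is tangent to $\partial\Sigma$. Hence so is $\partial_iF_i(\pi u)$, whereas $u-\pi u$ is normal.

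Apply \eqref{ito} to mollifications of $\eta$, drop the viscous term, and pass to the limit. This gives $\E\int\eta(u_t)\rho\le C\int_0^t\E\int\eta(u_s)\rho\,ds$, so $\eta(u)=0$.
\end{proof}

It remains to check the hypotheses of the lemma in the three cases. In (i), $\partial\Sigma$ is finite.

In (ii), $\Sigma$ is convex and compact, and $DF$ is bounded on it because $|\mathsf m|\le K\mathsf r$. Apart from two corners, the boundary consists of the curves $\mathsf m/\mathsf r=\pm(K-\mathsf r^\vartheta/\vartheta)$. Their tangent vectors $(1,\mathsf m/\mathsf r\mp\mathsf r^\vartheta)$ are eigenvectors of $DF$.

In (iii), $F$ is homogeneous of degree one and smooth on $\Sigma\setminus\{0\}$, so it is Lipschitz on $\Sigma$. On the boundary we have $\mathsf p=0$ and $F_i(u)=-(\mathsf m_i/\mathsf e)\,u$. The derivative of $F_i$ along a tangent vector is a linear combination of that vector and $u$, and both are tangent to the cone.

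Theorem \ref{thm:main}, applied to $F\circ\pi$, now gives the corollary.\hfill$\qed$

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

By Lemma \ref{lem:inv} we may replace $F$ by its Lipschitz truncation, and $|u|\le1$. The variational theory also applies to $u-u_0$ without a weight, so $u-u_0\in L^2(\Omega\times(0,T);H^1(\R))$.

\emph{Step 1: $u_t$ is non-increasing.} Keep only $\beta_1,\dots,\beta_N$ in the stochastic integral and leave $\kappa$ unchanged. This equation is coercive, and its linear part has smooth coefficients. Its solution $u^N$ has $\partial_xF(u^N)\in L^2(\Omega\times(0,T)\times\R)$. Linear regularity theory \cite[Chapter 4]{RL} then shows that $g=\partial_xu^N$ is a variational solution of
\[
dg=\big[(\nu+\kappa)\partial_x^2g+\partial_x(F'(u^N)g)\big]dt+\sum_{j\le N}\partial_x(\beta_jg)\,dZ^j .
\]
It\^o's formula for $\int g_+^2$ and Gronwall's lemma give $g\le0$. The energy estimate for $u^N-u$ gives
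\[
\E\|u^N_t-u_t\|_{L^2}^2\le C_{\nu,t}\,\E\int_0^t\sum_{j>N}\|\beta_j\partial_xu_s\|_{L^2}^2\,ds\to0 .
\]
So $u_t$ decreases from $1$ to $-1$. Writing $\delta_zu=u(\cdot+z)-u$, we see that $|\delta_zu_t|$ is non-decreasing in $z>0$, and that
\begin{equation}\label{bv}
|\delta_zu_t|\le2,\qquad\int|\delta_zu_t|\,dx=2z .
\end{equation}

\emph{Step 2: dissipation.} Apply \eqref{ito} with $\eta(a)=a^2$ and $\psi=\zeta(\cdot/R)$, where $\zeta\in C_c^\infty(\R;[0,1])$ equals one near the origin. We get
\begin{align*}
0\le\E\int(1-u_T^2)\psi={}&\int(1-u_0^2)\psi+2\nu\,\E\int_0^T\!\!\int|\partial_xu|^2\psi\\
&+\E\int_0^T\!\!\int\Big[(\nu+\kappa)(1-u^2)\psi''-\tfrac23u^3\psi'\Big].
\end{align*}
As $R\to\infty$, the last line tends to $-\frac43T$. Therefore, for every $\alpha\in(0,1)$,
\begin{equation}\label{diss}
\mathcal D:=2\nu\,\E\int_0^T\!\!\int|\partial_xu|^2\,dx\,dt\ge\tfrac43T-2 .
\end{equation}
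We take $T=2$, so that $\mathcal D\ge\frac23$.

\emph{Step 3: the tensored equation.} Put $S_k(z)=\E\int_0^2\int(\delta_zu)^k\,dx\,dt$ for $k=2,3$. The computation \eqref{tensor}, with $\Psi=(a-b)^2$ and weight $1$, gives the K\'arm\'an--Howarth relation
\[
2\mathcal D=(Q+2\nu)S_2''-\tfrac13S_3'+\int|\delta_zu_0|^2-\E\int|\delta_zu_2|^2 .
\]
For the flux term we used that $2\int\delta_zu\;\partial_x\delta_z(u^2/2)\,dx=\frac13\partial_z\int(\delta_zu)^3dx$.

Integrate this relation against $\nu^{-1}\varsigma(z/\nu)$, where $\varsigma\in C_c^\infty(\frac12,1)$ is a probability density, and move the derivatives off $S_2$ and $S_3$. By \eqref{Qscale}, $|Q^{(i)}(z)|\le Cz^{2\alpha-i}$ for $i=0,1,2$ and $0<z\le1$. By Step 1, $|S_3(z)|\le2S_2(z)\le2S_2(\nu)$ for $0<z\le\nu$. Hence
\[
\tfrac43\le C\big(\nu^{2\alpha-2}+\nu^{-1}\big)S_2(\nu)+4\nu .
\]
Since $\alpha\ge1/2$, it follows that $S_2(\nu)\ge c\nu$ for small $\nu$. By \eqref{bv},
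\begin{equation}\label{jump}
\E\int_0^2\sup_{x\in\R}|\delta_\nu u_t(x)|\,dt\ge\frac c2 .
\end{equation}

\emph{Step 4: localization.} Test the equation for $1+u$ against $\rho(\cdot-R)$, and note that $|F(u)-F(-1)|\le1+u$. By monotonicity and Gronwall's lemma, for $t\le2$ and $\nu\le1$,
\[
\E[1+u_t(R)]\le C\,\E\int(1+u_t(x))\rho(x-R)\,dx\le C\int(1+u_0(x))\rho(x-R)\,dx .
\]
The right-hand side tends to zero as $R\to\infty$. In the same way, $\E[1-u_t(1-R)]\to0$ uniformly in $t\le2$ and $\nu\le1$. For $|x|\ge R$ we have
\[
|\delta_\nu u_t(x)|\le(1+u_t(R))+(1-u_t(1-R)).
\]
Thus, for large $R$ and small $t_0$, restricting \eqref{jump} to $|x|\le R$ and $t\ge t_0$ lowers its left-hand side by at most $c/4$. This proves the estimate of the theorem.

Along a sequence that is tight in $C((0,\infty)\times\R)$, the supremum of $|\delta_\nu u^\nu|$ over $[t_0,2]\times[-R,R]$ would tend to zero in probability. As it is bounded by $2$, this contradicts the estimate.\hfill$\qed$

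\end{document}
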